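\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{algorithm}{Algorithm}[section]

\newcommand{\dt}{{\Delta t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Law}{\operatorname{Law}}

\title{Mixing of Navier-Stokes flows and exponential ergodicity of non-convex SDEs driven by fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convergence to statistical equilibrium under Gaussian forcing with long memory, using a data assimilation scheme as a coupling. For the 2D Navier-Stokes equations at any viscosity, driven by fractional Brownian motion in a finite but large enough set of directions, we prove that the stationary solution is unique. Laws of solutions approach it at the rate $\exp(-ct^{2\min\{H,1-H\}})$, for every Hurst index $H\in(0,1)$. The theorem also covers a wide class of stationary Gaussian forces, with an exponential rate when the correlations are integrable. For the finite dimensional equations with non-convex drift studied by Hairer in 2005, we improve the known algebraic rate in total variation to an exponential one, for every $H\ne1/2$.
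\end{abstract}

\section{Introduction}

A randomly stirred dissipative system is expected to forget its initial state and settle into a single statistical equilibrium. For the 2D Navier-Stokes equations (NSE) this is well understood when the force is white in time or consists of independent kicks; see \cite{EMS01,BKL02,HM06,KS12}. The solution is then a Markov process, and an unsuccessful attempt to couple two solutions can simply be repeated.

Much less is known when the force has memory, the standard example being fractional Brownian motion (fBm) with Hurst index $H\neq1/2$. Hairer \cite{H05} treated stochastic differential equations (SDEs) with additive fBm and a drift that contracts only at large distances. He proved convergence in total variation at a rate $t^{-\gamma}$ with $\gamma<1/8$, and algebraic rates were later obtained for multiplicative noise \cite{FP17,DPT19}. Faster rates have required near convexity. Panloup and Richard \cite{PR20} proved a stretched exponential rate for drifts that are nowhere expanding, and Li and Sieber \cite{LS22} an exponential rate when the expansion is sufficiently weak. To our knowledge, it has remained open whether the rate is exponential in Hairer's setting. For the NSE, Kuksin and Shirikyan \cite{KS25} proved mixing under bounded stationary forces that depend exponentially weakly on their remote past. The NSE with fBm are well-posed \cite{FSV13}, but we know of no proof that their equilibrium is unique at large Reynolds number.

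Our approach to both questions comes from continuous data assimilation \cite{AOT14}. There, a model $v$ is driven towards a flow $u$ by a nudging term $-\mu I_h(v-u)$, where $I_h$ is an interpolant of resolution $h$. Larios, Rebholz, and Zerfas \cite{LRZ19} analyzed time stepping schemes of this kind. Their key estimate is that the error contracts at every step, provided $\mu$ dominates the nonlinearity, $\mu h^2$ is dominated by the viscosity, and the step is small. The force cancels from the error equation, so its dependence on time plays no role. This is the feature we exploit. Nudging with sampled data was also studied in \cite{FMT16}. Its use as a coupling, which rests on the estimate of Foias and Prodi \cite{FP67}, is well established for white noise; see \cite{GMR17,BKS20}, and \cite{NP26} for a recent application.

The equations we consider are
\begin{equation}\label{nse}
du+(u\cdot\nabla u-\nu\Delta u+\nabla p)\,dt=f\,dt+\sum_{k=1}^N\sigma_k\,dB_k,\qquad \nabla\cdot u=0,\qquad u|_{\partial\Omega}=0,
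\end{equation}
where the $B_k$ are independent copies of a Gaussian process with stationary increments, and
\begin{equation}\label{sde}
dX=F(X)\,dt+\sigma\,dB,\qquad X\in\R^d,
\end{equation}
where $B$ is an fBm and $\sigma$ is an invertible matrix. Theorem \ref{main} gives uniqueness of the stationary solution of \eqref{nse}, with a mixing rate, as soon as the $\sigma_k$ resolve a small enough length. Their amplitudes may be arbitrarily small. Theorem \ref{sdethm} gives exponential convergence for \eqref{sde} under hypotheses that include those of \cite{H05}.

The obstacle created by memory is that a failed coupling attempt biases the future of the noise. In \cite{H05} one waits for this bias to fade, and the waiting makes the rate algebraic. We instead write the noise as a train of small, independent Gaussian pulses plus an independent remainder. The remainder carries all of the memory. Both solutions receive the same remainder, so it cancels from the error equation, and the nudging is delivered through the pulses. Splitting a short range part off a Gaussian field is a familiar device in percolation theory, see e.g. \cite{DGRS23}. When $H<1/2$, the noise has too little power at low frequencies to contain a uniform train of ordinary pulses. We then let the amplitudes vary in time for \eqref{nse}, and use pulses of zero net impulse for \eqref{sde}.

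Section 2 collects notation and tools. Section 3 defines the coupling and proves the result for the NSE, and section 4 treats SDEs. Examples are given in section 5.

\section{Notation and Preliminaries}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$. The closures of the divergence free test fields in $L^2$ and $H^1_0$ are $L^2_{\rm div}$ and $V$, and $C_P$ is the Poincar\'e constant. We fix $\nu>0$ and $f\in V'$. The form $b(u,v,w)=(u\cdot\nabla v,w)$ on $V$ is antisymmetric in its last two arguments, and
\begin{equation}\label{bb}
|b(u,v,w)|\le\|u\|_{L^4}\|\nabla v\|\|w\|_{L^4}\le M\|\nabla u\|\|\nabla v\|\|\nabla w\|,\qquad \|w\|_{L^4}^2\le\sqrt2\,\|w\|\|\nabla w\|.
\end{equation}

The forcing profiles $\sigma_k\in V$ satisfy $\sum_k\|\nabla\sigma_k\|^2\le\Sigma^2$. Put $\sigma a=\sum_k a_k\sigma_k$ for $a\in\R^N$. Let $X_h$ be the range of $\sigma$, let $\sigma^\dagger:X_h\to\R^N$ be a linear right inverse, and let $I_h$ be the $L^2$ projection onto $X_h$. The resolution $h$ is a number such that
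\begin{equation}\label{interp}
\|\chi-I_h\chi\|\le h\|\nabla\chi\|\qquad\text{for all }\chi\in V.
\end{equation}
For every $u_0\in L^2_{\rm div}$ and every continuous path $B$, equation \eqref{nse} has a unique weak solution in $C([0,\infty);L^2_{\rm div})\cap L^2_{loc}([0,\infty);V)$. It is constructed by subtracting $\sigma B$, and depends continuously on $(u_0,B)$; see \cite{F94,KS12}.

\subsection{Noise preliminaries}

The components of $B$ are independent copies of a continuous centered Gaussian process on $\R$ with stationary increments, vanishing at $0$. Its spectral measure $\rho$ is defined by
\[
\E\Big|\int\chi\,dB_1\Big|^2=\int|\hat\chi|^2\,d\rho
\]
for step functions $\chi$, where $\hat\chi$ is the unitary Fourier transform. For fBm, $d\rho=c_H|\lambda|^{1-2H}d\lambda$. We measure the strength of the memory by
\[
\Lambda(T)=1+\sup\Big\{\E\Big|\int_0^T\chi\,dB_1\Big|^2:\ \|\chi\|_{L^2(0,T)}\le1\Big\}.
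\]
Splitting the interval in half shows that $\Lambda(2T)\le2\Lambda(T)$. We allow two types of noise, each with a rate function $\omega(T)$.
\begin{description}
\item[Type I.] $d\rho\ge c\,e^{-|\lambda|^\gamma}d\lambda$ for some $c>0$ and $\gamma\in(0,1)$, and $\Lambda(T)$ is finite and $o(T)$. We set $\omega(T)=T/\Lambda(T)$.
\item[Type II.] $B$ is an fBm with $H<1/2$. We set $\omega(T)=T^{2H}$.
\end{description}
An fBm with $H\ge1/2$ is of type I with $\omega(T)\ge cT^{2-2H}$ for $T\ge1$. Indeed, for $H>1/2$ its derivative has covariance $c|t-t'|^{2H-2}$, so $\Lambda(T)\le CT^{2H-1}$.

The Cameron-Martin space $\K$ consists of the continuous paths $Y$ with $Y(0)=0$ for which
\[
|Y|_\K=\sup\Big\{\int\chi\,dY:\ \E\Big|\int\chi\,dB_1\Big|^2\le1\Big\}
\]
is finite. For vector valued paths we add the squared norms of the components. If $d\rho\ge\rho_0\,d\lambda$ and $Y'\in L^2$ has compact support, then Cauchy-Schwarz gives
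\begin{equation}\label{cm}
|Y|_\K^2\le\int|\widehat{Y'}|^2\rho_0^{-1}\,d\lambda .
\end{equation}
For type II noise, $\K$ is the homogeneous Sobolev space of order $H+1/2$, see \cite{P11}. Together with the fractional Morrey inequality, this gives, for bounded intervals $I$,
\begin{equation}\label{morrey}
|Y|_\K=c\,[Y]_\R,\qquad \osc_I Y\le C|I|^H[Y]_I,\qquad\text{where }\ [Y]_I^2=\int_I\!\int_I\frac{|Y(t)-Y(t')|^2}{|t-t'|^{2+2H}}\,dt\,dt'.
\end{equation}
Note that $[Y]_I^2$ is superadditive in $I$.

The next lemma separates the pulses from the remainder. We apply it to each component of $B$.

\begin{lemma}\label{split}
Let $(Y_n)$ be a finite or countable family in $\K$ with $|\sum a_nY_n|_\K^2\le\sum a_n^2$ for all finite real sequences $(a_n)$. On an enlarged probability space there are independent standard normal variables $\zeta_n$ such that $r=B_1-\sum\zeta_nY_n$ is independent of $(\zeta_n)$.
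\end{lemma}
\begin{proof}
Let $\xi_n$ be the element of the closed linear span of $B_1$ with $\E\,\xi_nB_1(t)=Y_n(t)$ for all $t$. The covariance matrix of $(\xi_n)$ is the Gram matrix $\Gamma\le I$ of $(Y_n)$. Take an independent centered Gaussian sequence $(\xi_n')$ with covariance $I-\Gamma$, and put $\zeta_n=\xi_n+\xi_n'$. The series converges in mean square because $\sum Y_n(t)^2\le\E B_1(t)^2$. Finally, $(r,\zeta)$ is jointly Gaussian and $\E\,\zeta_nr(t)=Y_n(t)-Y_n(t)=0$.
\end{proof}

As in \cite{H05}, initial data may depend on the past of the noise. We call $u_0$ \emph{admissible} if it is a measurable function of $B|_{(-\infty,0]}$ and of a random variable $\vartheta$ independent of $B$. Let $\theta_tB=B(t+\cdot)-B(t)$. A solution with admissible data is \emph{stationary} if the law of $(u(t),\theta_tB)$ does not depend on $t\ge0$. Paths carry the topology of locally uniform convergence. The same terms apply to \eqref{sde}.

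\begin{lemma}\label{exist}
Suppose that the time averages of $\Law(u(t))$ for $u_0=0$ are tight. Then there is a stationary solution whose marginal law is a limit point of these averages.
\end{lemma}
\begin{proof}
A joint law of $(u_0,B)$ with the correct second marginal is admissible exactly when $u_0$ and $B$ are conditionally independent given $B|_{(-\infty,0]}$. This means that $\E\,\Phi(u_0)G(B)=0$ for all bounded continuous $\Phi$ and all bounded measurable $G$ whose conditional mean given $B|_{(-\infty,0]}$ is zero. The condition is convex. It is also weakly closed, since the law of $B$ is fixed and $G$ can be approximated in $L^1$ by bounded continuous functions. The continuous semiflow $(u_0,B)\mapsto(u(t),\theta_tB)$ preserves admissibility, so the Krylov-Bogolyubov argument applies.
\end{proof}

\subsection{Additional preliminaries}

We use two forms of Gaussian concentration \cite{B75,L96}. If $\PP(B\in A)\ge1/2$ and $x\geq0$, then
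\begin{equation}\label{borell}
\PP\big(B\notin A+\{Y:|Y|_\K\le x\}\big)\le e^{-x^2/2}.
\end{equation}
If $G$ is measurable and $|G(B+Y)-G(B)|\le L|Y|_\K$ for all $Y\in\K$, then
\begin{equation}\label{herbst}
\E e^{G(B)}\le e^{\E G(B)+L^2/2}.
\end{equation}

For a nonnegative sequence $(x_j)_{0\le j<T}$, extended by zero, define
\[
x^*(s)=\sup_{k\ge0}\frac1{k+1}\sum_{|j-s|\le k}x_j .
\]

\begin{lemma}\label{count}
For every integer $D\ge1$ and $\kappa\in(0,1]$, the number of $s\in D\mathbb Z$ with $x^*(s)>1$ is at most $\sum_jx_j^\kappa+6D^{-1}\sum_jx_j$.
\end{lemma}
\begin{proof}
There are finitely many such $s$. For each, choose $I=[s-k,s+k]$ with $\sum_Ix_j>k+1$. By the Vitali lemma, there is a disjoint subfamily whose triples cover all these intervals. The triple of $I$ contains at most $1+6k/D$ points of $D\mathbb Z$. Now use $1\le(\sum_Ix_j)^\kappa\le\sum_Ix_j^\kappa$ and $k\le\sum_Ix_j$.
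\end{proof}

Section 4 needs a time dependent version of Harris' theorem, proved as in \cite{HM11}. The total variation distance is normalized to be at most $1$.

\begin{lemma}\label{harris}
Let $P_0,\dots,P_{T-1}$ be Markov kernels on $\R^d$ with
\begin{equation}\label{drift}
\int|z|\,P_j(y,dz)\le\kappa|y|+C_0,\qquad 0<\kappa<1,\quad C_0>0,
\end{equation}
and put $R_0=4C_0/(1-\kappa)^2$. Suppose there are $p>0$ and a set of indices $\mathcal J$ such that
\begin{equation}\label{overlap}
\|P_j(y,\cdot)-P_j(y',\cdot)\|_{TV}\le1-p\qquad\text{if }j\in\mathcal J\text{ and }|y|+|y'|\le R_0 .
\end{equation}
Then the laws at time $T$ of the chains started from any $y$ and $y'$ are at distance at most $C(1+|y|+|y'|)e^{-c|\mathcal J|}$, where $c,C>0$ depend only on $\kappa,C_0,p$.
\end{lemma}
\begin{proof}
Any product of consecutive kernels satisfies \eqref{drift} with $C'=C_0/(1-\kappa)$ in place of $C_0$. It satisfies \eqref{overlap} if its first factor does. Put $S=|y|+|y'|$, $a=p/(4C')$, and $d(y,y')=(1+aS)1_{y\ne y'}$. Under a maximal coupling for a product that begins in $\mathcal J$, the new value of $d$ has mean at most $1-p/2+\kappa aS$ if $S\le R_0$, and at most $1+\frac{1+\kappa}2aS$ if $S>R_0$. In both cases the mean is at most $e^{-c}d(y,y')$. The result follows by cutting the full product just before each $j\in\mathcal J$.
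\end{proof}

\section{A nudging coupling for the NSE and its analysis}

Fix an integer time horizon $T$. Let $D=1$ for type I noise and $D=\lceil T^{1-2H}\rceil$ for type II, and define the set of \emph{starting times}
\[
\St=D\mathbb Z\cap[T/4,T/2].
\]
We take $T$ large enough that $|\St|\ge T/(8D)\ge\omega(T)/16$. No constant in this section depends on $T$.

Let $1/\dt$ be an integer and $t_n=n\dt$. Fix a smooth $\phi\ge0$ supported in $[0,1]$ with $\int\phi=1$. For type I noise we also require $|\hat\phi(\lambda)|\le Ce^{-|\lambda|^{\gamma'}}$ for some $\gamma'\in(\gamma,1)$, which holds for a suitable Gevrey bump. For $0\le t_n<T$, define the pulses
\[
\phi_n(t)=\phi\Big(\frac{t-t_n}{\dt}\Big),\qquad \epsilon_n=\frac{\epsilon}{1+(\lfloor t_n\rfloor\bmod D)},\qquad Y_n(t)=\epsilon_n\int_0^t\phi_n .
\]
Lemma \ref{wp} below shows that Lemma \ref{split} applies when $\epsilon$ is small. Thus $B=r+\sum\zeta_nY_n$, with standard normal vectors $\zeta_n\in\R^N$, and $r=B$ on $(-\infty,0]$. Let $U_n$ be uniform on $(0,1)$. We take $r$, $\vartheta$, and all the $\zeta_n$ and $U_n$ to be independent.

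\begin{algorithm}\label{alg}
Let $u_0,v_0$ be admissible. For $n=0,1,\dots,T/\dt-1$, compute
\[
a_n=-\mu\,\epsilon_n^{-1}\sigma^\dagger I_h\big(v(t_n)-u(t_n)\big).
\]
If $U_n\le\exp\big(\frac12|\zeta_n|^2-\frac12|\zeta_n+a_n|^2\big)$, \emph{accept} the step and set $\zeta_n'=\zeta_n+a_n$. Otherwise \emph{reject} it, and let $\zeta'_n$ be the reflection of $\zeta_n$ in the hyperplane $a_n^\perp$. On $[t_n,t_{n+1}]$, advance $u$ by \eqref{nse} with the noise $B$, and advance $v$ by \eqref{nse} with the noise $\tilde B=r+\sum\zeta'_mY_m$.
\end{algorithm}

\begin{remark}
The choice of $\zeta_n'$ is the reflection-maximal coupling of Gaussian vectors, as used in \cite{BEZ20}. On an accepted step, $v$ is a data assimilation solution with reference flow $u$. That is, $w=v-u$ and $w^n=w(t_n)$ satisfy, for all $\chi\in V$,
\begin{equation}\label{err}
\langle w_t,\chi\rangle+\nu(\nabla w,\nabla\chi)+b(u,w,\chi)+b(w,u,\chi)+b(w,w,\chi)=-\mu\phi_n(t)(I_hw^n,\chi).
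\end{equation}
\end{remark}

We begin by checking that the algorithm is well defined and is a coupling.

\begin{lemma}\label{wp}
For each $\dt$ there is $\epsilon>0$, independent of $T$, for which $(Y_n)$ satisfies the hypothesis of Lemma \ref{split}. With this choice, $(\tilde B,\vartheta)$ has the same law as $(B,\vartheta)$.
\end{lemma}
\begin{proof}
Let $Y=\sum x_nY_n$. For type I noise, \eqref{cm} and the decay of $\hat\phi$ give
\[
|Y|_\K^2\le C\epsilon^2\int\Big|\sum_nx_ne^{-i\lambda t_n}\Big|^2\frac{d\lambda}{1+\lambda^2}\le C\epsilon^2\sum_nx_n^2,
\]
where we used Parseval's identity on each period. For type II noise, $|\lambda|^{2H-1}$ is a multiple of the Fourier transform of $|t|^{-2H}$, so
\[
|Y|_\K^2\le C\sum_{n,m}\frac{|x_nx_m|\epsilon_n\epsilon_m}{(1+|t_n-t_m|)^{2H}}\le C\sum_nx_n^2\sum_m\frac{\epsilon_m^2}{(1+|t_n-t_m|)^{2H}} .
\]
The sum of $\epsilon_m^2$ over a window $iD\le t_m<(i+1)D$ is at most $C\epsilon^2$. Hence the inner sum is at most
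\[
C\epsilon^2\Big(1+\sum_{1\le i\le T/D}(iD)^{-2H}\Big)\le C\epsilon^2\big(1+T^{1-2H}/D\big)\le C\epsilon^2 .
\]
This proves the first claim.

Let $g$ be the standard normal density on $\R^N$. Condition on $r$, $\vartheta$ and $(\zeta_m,U_m)_{m<n}$, which determine $a_n$. Acceptance contributes $\min\{g(x),g(x-a_n)\}$ to the density of $\zeta_n'$, and rejection contributes $(g(x)-g(x-a_n))_+$. These add up to $g(x)$. So the $\zeta_n'$ are independent standard normal vectors, independent of $(r,\vartheta)$.
\end{proof}

Next we prove long time stability. It\^o's formula is not available, so we replace the noise by a nearby path of finite energy, in the spirit of the taut strings of \cite{LSe15}. Call $s\in\St$ \emph{regular} for $u$ if
\begin{equation}\label{reg}
\|u(s)\|\le R\qquad\text{and}\qquad\int_s^t\|\nabla u\|^2\le K_0(1+t-s)\quad\text{for }s\le t\le T.
\end{equation}

\begin{lemma}\label{stab}
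Let $c_0=\nu C_P^{-2}$. There are $R,K_0,c,C>0$, depending only on $\Omega,\nu,\|f\|_{V'},\Sigma$ and $\rho$, with the following property. For any solution of \eqref{nse}, at least three quarters of the starting times are regular, except on an event of probability at most
\[
e^{-c\omega(T)}+\PP\big(\|u_0\|>e^{c_0T/8}\big).
\]
Moreover, $\E\int_0^T\|\nabla u\|^2\le CT$ if $u_0=0$.
\end{lemma}
\begin{proof}
For a path $Y$ and $\delta>0$, let $e_j^\delta(Y)$ be the infimum of $\int_j^{j+1}\|\nabla\sigma g'\|^2$ over those $g\in H^1(j,j+1;\R^N)$ that agree with $Y$ at both endpoints and satisfy $\max\|\nabla\sigma(Y-g)\|<\delta$. This is an upper semicontinuous function of $Y$, and
\begin{equation}\label{subadd}
e_j^{2\delta}(Y+\tilde Y)\le2e_j^\delta(Y)+2e_j^\delta(\tilde Y).
\end{equation}
Fix $\delta=\nu/(8M)$ and write $e_j=e_j^{2\delta}(B)$.

We first bound $u$ in terms of the $e_j$. On each unit interval choose a competitor $g$ with energy at most $1+e_j$, and put $z=\sigma(B-g)$. Then $z$ vanishes at integer times and $\|\nabla z\|\le2\delta$. The function $y=u-z$ satisfies
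\[
\frac12\frac d{dt}\|y\|^2+\nu\|\nabla y\|^2=-b(y,z,y)-b(z,z,y)-\nu(\nabla z,\nabla y)+\langle f+\sigma g',y\rangle .
\]
By \eqref{bb}, $|b(y,z,y)|\le\frac\nu4\|\nabla y\|^2$. Young's inequality for the other terms gives
\begin{equation}\label{energy}
\frac d{dt}\|y\|^2+\nu\|\nabla y\|^2\le C\big(1+\|\nabla\sigma g'\|^2\big).
\end{equation}
Suppose $s\in\St$, $e^*(s)\le K$ and $\|u_0\|\le e^{c_0T/8}$. The Poincar\'e and Gronwall inequalities yield
\[
\|u(s)\|^2\le1+C\sum_{k\ge1}e^{-c_0k}\big(1+K(k+1)\big).
\]
Integrating \eqref{energy} from $s$ to $t$ then gives \eqref{reg}, with $R$ and $K_0$ determined by $K$. It remains to find $K$ such that $e^*(s)\le K$ for three quarters of the $s\in\St$, with probability at least $1-e^{-c\omega(T)}$.

We next treat typical paths. By Kolmogorov's criterion, for some $\alpha>0$ the $\alpha$-H\"older seminorm $Z$ of $\sigma B:[0,1]\to V$ has all moments, with bounds depending only on $\Sigma$ and $\rho$. Piecewise linear interpolation on $m=\lfloor(Z/\delta)^{1/\alpha}\rfloor+1$ equal pieces shows that $e_0^\delta(B)\le m^2\delta^2$. Thus $\E e_0^\delta(B)\le C$, which with \eqref{energy} proves the last claim of the lemma. The sequence $e_j^\delta(B)$ is stationary. By the maximal ergodic inequality, there is $K_1$ such that $\PP\big((e^\delta(B))^*(s)>K_1\big)\le1/16$ for each $s$. Let $A$ be the set of paths for which this bound is exceeded at no more than $|\St|/8$ starting times. Markov's inequality gives $\PP(B\in A)\ge1/2$.

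Finally we treat perturbations $Y$ with $|Y|_\K^2\le\eta\,\omega(T)$, where $\eta\le1$. We claim that there are $x_j\geq0$ with
\begin{equation}\label{xj}
e_j^\delta(Y)\le C_*+x_j,\qquad \sum_{0\le j<T}x_j\le C\eta T,\qquad\sum_{0\le j<T}x_j^\kappa\le C\eta T/D,
\end{equation}
where $\kappa=1$ for type I and $\kappa=2H$ for type II. For type I, duality gives $\int_0^T|Y'|^2\le\Lambda(T)|Y|_\K^2\le\eta T$, and we take $g=Y$. For type II, let $I=[j,j+1]$ and interpolate $Y$ linearly on $m$ equal pieces $I_i$. By \eqref{morrey}, the error is at most $C\Sigma m^{-H}[Y]_I$. This is less than $\delta$ for $m=\lfloor(C\Sigma[Y]_I/\delta)^{1/H}\rfloor+1$. The energy is then at most
\[
\sum_im\,\big(C\Sigma m^{-H}[Y]_{I_i}\big)^2\le m\delta^2\le C_*\big(1+[Y]_I^{1/H}\big).
\]
With $x_j=C_*[Y]_I^{1/H}$ we have $\sum x_j^{2H}\le C\eta T^{2H}$ and $\sum x_j\le(\sum x_j^{2H})^{1/(2H)}$. This proves \eqref{xj}.

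By Lemma \ref{count}, for small $\eta$ there are at most $|\St|/8$ starting times with $x^*(s)>1$. By \eqref{borell}, $B$ is the sum of a path in $A$ and such a $Y$, except with probability $e^{-\eta\omega(T)/2}$. In that case \eqref{subadd} gives $e^*(s)\le K:=2K_1+4C_*+2$ for three quarters of the starting times.
\end{proof}

The following lemma is the data assimilation estimate. It follows the pattern of \cite{LRZ19}, with the same kind of restrictions on $\mu$, $h$ and $\dt$, but it needs only the averaged bound \eqref{reg}.

\begin{lemma}\label{nudge}
Let $\mu=2+4K_0/\nu$ and suppose $2\mu h^2\le\nu$. For all small enough $\dt$ the following holds. If $s$ is regular for $u$, $\|v(s)\|\le R$, and all steps between $s$ and $t_l$ are accepted, then
\[
\|v(t)-u(t)\|\le Ce^{-(t-s)}\qquad\text{for }s\le t\le t_l .
\]
\end{lemma}
\begin{proof}
Here $C$ may depend on $\mu$, $R$ and $X_h$, but not on $\dt$. Consider an accepted step with $\|w^n\|^2\le4R^2e^\mu$. Put $m(t)=\frac2\nu\int_{t_n}^t\|\nabla u\|^2$ and $m_n=m(t_{n+1})$. We claim that
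\begin{equation}\label{onestep}
\|w^{n+1}\|^2\le e^{2m_n-\mu\dt}\|w^n\|^2 .
\end{equation}
Choosing $\chi=w$ in \eqref{err}, and using \eqref{bb} and Young's inequality, we get
\begin{equation}\label{wen}
\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2\le m'\|w\|^2-2\mu\phi_n(I_hw^n,w).
\end{equation}
In particular,
\begin{equation}\label{crude}
\|w(t)\|\le e^{m(t)/2}(1+\mu\dt)\|w^n\|\qquad\text{on }[t_n,t_{n+1}].
\end{equation}
If $m_n\ge3\mu\dt$, this already implies \eqref{onestep}.

Suppose instead that $m_n<3\mu\dt$. Then $\int_{t_n}^{t_{n+1}}\|\nabla u\|^2\le C\dt$, and \eqref{wen}-\eqref{crude} give
\[
\sup_{[t_n,t_{n+1}]}\|w\|^2+\int_{t_n}^{t_{n+1}}\|\nabla w\|^2\le C\|w^n\|^2 .
\]
Test \eqref{err} with $\chi\in X_h$, and use \eqref{bb} and the inverse inequality $\|\nabla\chi\|\le C\|\chi\|$. With Cauchy-Schwarz in time and the bound on $\|w^n\|$, this yields
\[
\|I_h(w(t)-w^n)\|\le C\int_{t_n}^{t_{n+1}}\big(1+\|\nabla u\|+\|w\|\big)\|\nabla w\|+\mu\dt\|w^n\|\le C\dt^{1/2}\|w^n\| .
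\]
Hence both $(I_hw^n,w)$ and $\|I_hw\|^2$ differ from $\|I_hw^n\|^2$ by at most $C\dt^{1/2}\|w^n\|^2$. By \eqref{interp} and the restriction on $h$,
\[
\nu\|\nabla w\|^2\ge2\mu\|w-I_hw\|^2=2\mu\|w\|^2-2\mu\|I_hw\|^2 .
\]
So \eqref{wen} becomes
\[
\frac d{dt}\|w\|^2+(2\mu-m')\|w\|^2\le2\mu(1-\phi_n)\|I_hw^n\|^2+C\dt^{1/2}\|w^n\|^2 .
\]
The integrating factor $e^{2\mu(t-t_n)-m(t)}$ is $1+O(\dt)$, and $1-\phi_n$ has mean zero on the step. Therefore
\[
e^{2\mu\dt-m_n}\|w^{n+1}\|^2\le(1+C\dt^{3/2})\|w^n\|^2,
\]
and \eqref{onestep} follows once $C\dt^{1/2}\le\mu$.

By induction, \eqref{onestep} and \eqref{reg} give
\[
\|w^n\|^2\le4R^2\exp\Big(\frac4\nu\int_s^{t_n}\|\nabla u\|^2-\mu(t_n-s)\Big)\le4R^2e^\mu e^{-2(t_n-s)},
\]
which also supplies the bound on $\|w^n\|$ needed for the next step. By \eqref{crude}, the first inequality holds between grid points with an extra factor $e^{3\mu\dt}$, and hence so does the second.
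\end{proof}

We can now prove that \eqref{nse} is mixing.

\begin{theorem}\label{main}
Let the noise be of type I or II. There is $h_0>0$, depending only on $\Omega,\nu,\|f\|_{V'},\Sigma$ and $\rho$, such that if \eqref{interp} holds with $h\le h_0$, then \eqref{nse} has a stationary solution, and the joint law of this solution and the noise is unique. Let $\pi$ be its marginal law. There are $c,C>0$ such that
\[
\Big|\E\,\Phi(u(t))-\int\Phi\,d\pi\Big|\le C\big(1+\E\|u_0\|^2\big)e^{-c\,\omega(t)},\qquad t\ge1,
\]
for every admissible $u_0$ and every $1$-Lipschitz function $\Phi:L^2_{\rm div}\to[-1,1]$.
\end{theorem}

\begin{remark}
For fBm with any $H\in(0,1)$, the rate is $\exp(-ct^{2\min\{H,1-H\}})$. At $H=1/2$ we recover the known exponential mixing.
\end{remark}
\begin{remark}
Only an upper bound on the noise intensity enters $h_0$, and there is no smallness condition on $f$ or $1/\nu$. The constants $c$ and $C$ do depend on $\sigma$.
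\end{remark}

\begin{proof}
Take $R,K_0$ from Lemma \ref{stab} and $\mu$ from Lemma \ref{nudge}, and set $h_0=\sqrt{\nu/(2\mu)}$. Then choose $\dt$ by Lemma \ref{nudge} and $\epsilon$ by Lemma \ref{wp}. Run Algorithm \ref{alg} from admissible $u_0,v_0$. We will show that
\begin{equation}\label{close}
\|v(t)-u(t)\|+\Big|\frac d{dt}(\tilde B-B)(t)\Big|\le Ce^{-T/4}\qquad\text{for }3T/4\le t\le T,
\end{equation}
except on an event of probability at most
\begin{equation}\label{prob}
Ce^{-c\omega(T)}+\PP\big(\|u_0\|>e^{c_0T/8}\big)+\PP\big(\|v_0\|>e^{c_0T/8}\big).
\end{equation}

We first control the pulses. The variables $Z_j=\max\{|\zeta_n|:j\le t_n<j+1\}$ are independent and identically distributed, with Gaussian tails. Call $s\in\St$ \emph{tame} if $Z_j\le K_2(1+j-s)$ for $s\le j<T$. The number of starting times that are not tame is at most $\sum_jN_j$, where $N_j$ counts the $s\in D\mathbb Z$ with $s\le j$ and $Z_j>K_2(1+j-s)$. The $N_j$ are independent, and
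\[
\E e^{N_j}\le1+\sum_{k\ge0,\ k\equiv j\ ({\rm mod}\ D)}e^{k+1}\,\PP\big(Z_0>K_2(1+k)\big).
\]
Each $k$ occurs for at most $2T/D$ values of $j$. So for large $K_2$ we have $\E\exp(\sum_jN_j)\le e^{T/(64D)}$. Since $|\St|/4\ge T/(32D)$, three quarters of the starting times are tame, except with probability $e^{-T/(64D)}$.

Call $s\in\St$ a \emph{candidate} if it is tame, it is regular for $u$, and $\|v(s)\|\le R$. By Lemma \ref{wp}, Lemma \ref{stab} applies to $v$ as well as to $u$. Hence there are at least $|\St|/4$ candidates, outside an event whose probability is bounded by \eqref{prob}.

Let $\mathcal F_n$ be generated by $r$, $\vartheta$, \emph{all} the $\zeta_m$, and $U_0,\dots,U_{n-1}$. The whole path $u$ is $\mathcal F_0$-measurable. The vector $a_n$ and the event that $t_n$ is a candidate are $\mathcal F_n$-measurable, and $U_n$ is independent of $\mathcal F_n$. Begin an \emph{attempt} at the first candidate, and continue it until a step is rejected. Then begin a new attempt at the first candidate after that step, and so on. An attempt \emph{succeeds} if it reaches time $T$ without a rejection. Let $\ell_i$ be the number of steps in the $i$-th attempt, including the rejected one, with $\ell_i=\infty$ if that attempt succeeds or never begins.

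Suppose an attempt began at $s$ and is still running at $t_n=s+k\dt$. Since $s\in D\mathbb Z$, we have $\epsilon_n\ge\epsilon/(1+k\dt)$. Lemma \ref{nudge} and tameness give
\[
|a_n|\le C(1+k\dt)e^{-k\dt},\qquad|\zeta_n|\le K_2(1+k\dt).
\]
Given $\mathcal F_n$, the step is therefore accepted with probability at least
\[
\exp\big(-|a_n||\zeta_n|-\tfrac12|a_n|^2\big)\ge e^{-q_k},\qquad q_k=C(1+k\dt)^2e^{-k\dt}.
\]
So, conditionally on the information at its start, an attempt succeeds with probability at least $p=\exp(-\sum_kq_k)>0$, and has $\ell_i=k+1$ with probability at most $q_k$. For small $\alpha>0$, the conditional mean of $e^{\alpha\ell_i}1_{\ell_i<\infty}$ is then at most
\[
1-p+\sum_{k\geq0}\big(e^{\alpha(k+1)}-1\big)q_k\le1-p/2 .
\]
If there are exactly $m$ attempts and all of them fail, then there are at most $\ell_1+\dots+\ell_m$ candidates. By Markov's inequality, the probability that there are at least $|\St|/4$ candidates and no attempt succeeds is at most
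\[
e^{-\alpha|\St|/4}\sum_{m\ge1}(1-p/2)^m\le Ce^{-c\omega(T)}.
\]
A successful attempt starts no later than $T/2$, and during it $\frac d{dt}(\tilde B-B)=-\mu\phi_n\sigma^\dagger I_hw^n$. Lemma \ref{nudge} then gives \eqref{close}.

The embedding $V\subset L^2_{\rm div}$ is compact. Lemmas \ref{exist} and \ref{stab} therefore provide a stationary solution with a finite second moment. Given two stationary solutions, couple them as above and put $t=7T/8$. By \eqref{close}-\eqref{prob}, the distance between $(u(t),\theta_tB)$ and $(v(t),\theta_t\tilde B)$ tends to zero in probability as $T\to\infty$. Their laws do not depend on $T$, so they coincide.

For the rate, let $v$ be the stationary solution and take $T=\lceil t\rceil$, so that $\omega(t)/2\le\omega(T)\le T$. For large $t$, the estimate follows from \eqref{close}, \eqref{prob} and Chebyshev's inequality. Bounded $t$ are covered by increasing $C$.
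\end{proof}

\section{Extension to finite dimensional equations}

We now turn to \eqref{sde}, where $B$ is a $d$-dimensional fBm and $\sigma$ is invertible. Here the whole state can be nudged, so a gain that blows up at the end of a time interval synchronizes two solutions exactly. We assume that $F$ is locally Lipschitz, that $|F(x)|\le C(1+|x|)^q$ for some $q\ge1$, and that for some $C_1,C_2,C_3>0$,
\begin{equation}\label{A1}
(F(x)-F(y))\cdot(x-y)\le\min\{C_1-C_2|x-y|^2,\ C_3|x-y|^2\}.
\end{equation}
If $H>1/2$, we also assume that for some $L_1,L_2\ge0$,
\begin{equation}\label{sector}
|F(x)-F(y)|\,|x-y|\le L_1|x-y|^2-L_2\,(F(x)-F(y))\cdot(x-y).
\end{equation}

\begin{theorem}\label{sdethm}
Let $H\in(0,1)$, $H\neq1/2$. Under the assumptions above, \eqref{sde} has a stationary solution $X^*$, and the law of the process $X^*$ is unique. There are $c,C>0$ such that for every admissible $X_0$ and all $t\ge0$,
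\[
\big\|\Law\big(X(t+\cdot)\big)-\Law(X^*)\big\|_{TV}\le C\big(1+\E|X_0|\big)e^{-ct},
\]
where both laws are taken on $C([0,\infty);\R^d)$.
\end{theorem}

\begin{remark}
Condition \eqref{A1} is the stability assumption of \cite{H05}, and $C_3$ need not be small. For $H>1/2$, that paper also requires $F$ to be globally Lipschitz, which is \eqref{sector} with $L_2=0$. So the theorem applies wherever the algebraic rates of \cite{H05} do. The case $H=1/2$ is classical.
\end{remark}
\begin{remark}
The example $F(x)=-x$ shows that no faster than exponential rate holds in this class.
\end{remark}

\begin{proof}
Condition \eqref{A1} implies
\begin{equation}\label{A1b}
(F(x)-F(y))\cdot(x-y)\le C_4|x-y|-C_2|x-y|^2 .
\end{equation}
Let $X$ solve \eqref{sde} with a continuous path $Y$ in place of $B$, and let $o_j(Y)=\osc_{[j,j+1]}Y$. On $[j,j+1]$ put $z=\sigma(Y-Y(j))$. By \eqref{A1b}, $\frac d{dt}|X-z|\le C_4-C_2|X-z|+|F(z)|$, and so
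\begin{equation}\label{path}
|X(t)|\le e^{-C_2(t-j)}|X(j)|+C(1+o_j(Y))^q,\qquad j\le t\le j+1 .
\end{equation}
Thus solutions are global, and $\sup_t\E|X(t)|<\infty$ if $X_0=0$. Lemma \ref{exist} gives a stationary solution with a finite first moment.

Let $T=\lfloor t\rfloor$. Below we use Lemma \ref{split} to write $B=r+\beta$, with $\beta$ centered and independent of $r$. The process $\beta$ will vanish on $(-\infty,0]$, be constant on $[T,\infty)$, and have independent increment processes on the intervals $[j,j+1]$. Let $\bar X$ be the solution driven by $r$ with $\bar X(0)=0$. Then $w=X-\bar X$ satisfies
\[
dw=g(t,w)\,dt+\sigma\,d\beta,\qquad g(t,w)=F(\bar X(t)+w)-F(\bar X(t)).
\]
Given $(r,\vartheta)$, the sequence $w(0),\dots,w(T)$ is a Markov chain started at $X_0$, with kernels $P_j$ that depend on $r$. The path of $X$ after time $T$ is a function of $w(T)$ and $r$. We will verify \eqref{drift} and \eqref{overlap} with constants independent of $r$ and $T$, for a set $\mathcal J=\mathcal J(r)$ with $\PP(|\mathcal J|<T/2)\le e^{-T}$. Lemma \ref{harris} then bounds the distance between the laws after time $T$ of two solutions by
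\[
e^{-T}+\E\min\big\{1,\ C(1+|X_0|+|X_0'|)e^{-cT}\big\}.
\]
This gives both uniqueness and the stated estimate.

\medskip\noindent\emph{The case $H>1/2$.} Let $\alpha=H-1/2$, and let
\[
J^\alpha k(t)=\frac1{\Gamma(\alpha)}\int_0^t(t-t')^{\alpha-1}k(t')\,dt'.
\]
Since $0<\alpha<1/2$, the map $J^\alpha:L^2(0,1)\to H^\alpha(0,1)$ is an isomorphism \cite[Theorem 2.1]{GLY15}. Also, extension by zero is bounded from $H^\alpha(0,1)$ to $H^\alpha(\R)$, and $BV(0,1)$ embeds in $H^\alpha(0,1)$.

For $k\in L^2(0,T)$, define a path $Y^k$ with $Y^k(0)=0$ as follows. Its derivative vanishes outside $[0,T]$, and is obtained inside by applying $\epsilon J^\alpha$ to $k$ separately on each unit interval. The $H^\alpha(\R)$ norm can be computed from the $L^2$ norm and differences at distance at most $1$. Hence \eqref{cm} gives $|Y^k|_\K\le C\epsilon\|k\|_{L^2}$, with $C$ independent of $T$. Fix $\epsilon=1/C$, and apply Lemma \ref{split} with $k$ running through an orthonormal basis. We obtain $\beta(j+\cdot)-\beta(j)=\epsilon J^\alpha W_j$ on $[0,1]$, with independent Brownian motions $W_j$. It is enough to consider the interval $[0,1]$.

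To verify \eqref{drift}, put $y=w-\sigma\beta$ and $Z=\max_{[0,1]}|\sigma\beta|$. By \eqref{sector}, for $w\neq0$,
\[
y\cdot y'\le g\cdot w+Z|g|\le\Big(1-\frac{L_2Z}{|w|}\Big)\,g\cdot w+L_1Z|w| .
\]
Together with \eqref{A1b}, this shows that $y\cdot y'\le-c|y|^2$ whenever $|y|\ge C(1+Z)$. So $|w(1)|\le e^{-c}|w(0)|+C(1+Z)$, and $\E Z<\infty$.

To verify \eqref{overlap}, let $w$ start at $y_0$, and let $\tilde w$ start at $y_1$ and solve the nudged equation
\[
d\tilde w=g(t,\tilde w)\,dt+\psi\,dt+\sigma\,d\beta,\qquad\psi=-\frac2{1-t}(\tilde w-w).
\]
The function $Q=(\tilde w-w)/(1-t)^2$ satisfies $Q'=(g(t,\tilde w)-g(t,w))/(1-t)^2$. By \eqref{A1}, $|Q|\le e^{C_3}|y_1-y_0|$, so $\tilde w(1)=w(1)$. By \eqref{sector},
\[
|Q'|\le L_1|Q|-L_2\frac d{dt}|Q| .
\]
Therefore $\psi=-2(1-t)Q$ has $BV$ norm at most $C|y_1-y_0|$. It follows that $\psi=\epsilon\sigma J^\alpha k$ with $\|k\|_{L^2}\le C|y_1-y_0|$ surely. The process $k$ is adapted, because $J^\alpha$ is causal and is injective on each interval $[0,t]$.

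Now $\tilde w$ solves the equation without nudging, with $W_0$ replaced by $W_0+\int_0^\cdot k$. By Girsanov's theorem, the relative entropy of $P_0(y_0,\cdot)$ with respect to $P_0(y_1,\cdot)$ is at most $C|y_1-y_0|^2$. The Bretagnolle-Huber inequality gives \eqref{overlap} with $p=\frac12e^{-CR_0^2}$. So in this case $\mathcal J$ contains every index.

\medskip\noindent\emph{The case $H<1/2$.} Here we use pulses that return to zero,
\[
\beta(t)=\epsilon\sum_{0\le n<T/\tau}\zeta_n\,\varphi(t/\tau-n),
\]
where $1/\tau$ is an integer, $\varphi\in C_c^\infty(0,1)$ and $0\le\varphi\le1$. By \eqref{cm}, $|Y|_\K\le C\|Y\|_{H^1(\R)}$ for paths of this form, and the pulses have disjoint supports. So for any $\tau$ and $\varphi$ there is $\epsilon>0$, independent of $T$, such that Lemma \ref{split} applies and $\E\int_0^1|\sigma\beta'|\le1$. By \eqref{A1b},
\[
\frac d{dt}|w|\le C_4-C_2|w|+|\sigma\beta'| .
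\]
This gives \eqref{drift}, and the resulting $R_0$ does not depend on $\tau$ or $\varphi$.

Next we define $\mathcal J$. The functional $G(Y)=\sum_{0\le j<T}o_j(Y)$ is a seminorm, and $G(Y)\le C\sqrt T\,|Y|_\K$ by \eqref{morrey}. Since $r=\E[B\,|\,r]$, Jensen's inequality and \eqref{herbst} give $\E e^{G(r)}\le\E e^{G(B)}\le e^{CT}$. Thus $G(r)\le(C+1)T$, except with probability $e^{-T}$. Taking $q$-th roots in \eqref{path} and summing over $j$, we get
\[
\sum_{0\le j<T}\max_{[j,j+1]}|\bar X|^{1/q}\le C(T+G(r)).
\]
Hence there is $\bar R$, independent of $\tau$ and $\varphi$, such that $\mathcal J=\{j:\max_{[j,j+1]}|\bar X|\le\bar R\}$ has at least $T/2$ elements, except with probability $e^{-T}$. On these intervals, $g(t,\cdot)$ is locally bounded and locally Lipschitz, uniformly in $t$ and $r$.

We now choose the pulses. Let $R_1=R_0+2$. By \eqref{A1b} there is $A>0$ such that, on the intervals indexed by $\mathcal J$,
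\begin{equation}\label{inward}
g(t,y+\xi)\cdot\xi\le-4R_1A\qquad\text{for }|y|\le R_1,\ |\xi|=A .
\end{equation}
Let $\bar g\ge4R_1$ bound $|g(t,w)|$ there for $|w|\le R_1+A$. Take $\tau\le1/\bar g$, and take $\varphi$ equal to $1$ on $(0,1)$ outside a set of measure at most $R_1/\bar g$.

Consider one step of length $\tau$ within such an interval. The function $y=w-\sigma\beta$ agrees with $w$ at both ends of the step. It solves $y'=g(t,y+\varphi(t/\tau-n)\xi)$, where $\xi=\epsilon\sigma\zeta_n$. Suppose that $|\xi|\le A$, and that $|y|\le R_1-1$ at the start of the step. Then $|y|\le R_1$ throughout the step. The increment $\Xi(\xi)$ of $y$ is a Lipschitz function of $\xi$, with a uniform constant $L$. By \eqref{inward},
\[
\Xi(\xi)\cdot\xi\le\tau(-3R_1A+R_1A)=-2R_1\tau A\qquad\text{for }|\xi|=A .
\]
By Brouwer's theorem, the image of $\{|\xi|\le A\}$ under $\Xi$ contains the ball of radius $2R_1\tau$ about $0$. A Borel subset $E$ of that ball thus has a preimage of measure at least $L^{-d}|E|$. The density of $\xi$ is bounded below on $\{|\xi|\le A\}$, so
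\begin{equation}\label{minor}
\PP(\text{the increment lies in }E)\ge c|E| .
\end{equation}

Finally, we use \eqref{minor} to follow the nudged path $(1-t)y_0$, which solves $y'=-y/(1-t)$. Let $j\in\mathcal J$, $w(j)=y_0$ and $|y_0|\le R_0$. Let $E_n$ be the ball of radius $\tau/2$ about $(1-n\tau)y_0$. Every point of $E_n$ has norm at most $R_1-1$, and is within $2R_1\tau$ of every point of $E_{n+1}$. Applying \eqref{minor} $1/\tau$ times, we find that $P_j(y_0,\cdot)$ dominates a fixed positive multiple of Lebesgue measure on the ball of radius $\tau/2$ about $0$. This gives \eqref{overlap} and finishes the proof.
\end{proof}

\section{Examples}

We illustrate the hypotheses on the forcing profiles, the noise and the drift.

\subsection{Example 1: Forcing of the lowest modes}

Let $\chi_k$ be the orthonormal Stokes eigenfunctions, with eigenvalues $\lambda_k$. Take $\sigma_k=\alpha_k\chi_k$ for $k\le N$, with $\alpha_k\neq0$ and $\sum\lambda_k\alpha_k^2\le\Sigma^2$. Then \eqref{interp} holds with $h=\lambda_{N+1}^{-1/2}$, so Theorem \ref{main} applies for all large $N$. As the profiles need only lie in $V$, a basis of any exactly divergence free finite element space satisfying \eqref{interp} can be used instead.

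\subsection{Example 2: Stationary Gaussian forces}

Let $B_k'$ be a stationary Gaussian process with covariance $K(t)$. Then $\Lambda(T)\le1+\int_{-T}^T|K|$. The Ornstein-Uhlenbeck and Mat\'ern processes have integrable $K$ and spectral density $c(1+\lambda^2)^{-m}$, so the mixing is exponential. The covariances $(1+|t|)^{-a}$, with $0<a<1$, and $1/\log(e+|t|)$ are mixtures of exponentials $e^{-x|t|}$. Their spectral densities are therefore at least $c(1+\lambda^2)^{-1}$, and Theorem \ref{main} gives the rates $\exp(-ct^a)$ and $t^{-c}$, respectively.

\subsection{Example 3: The double well}

Let $F(x)=x-|x|^2x$ on $\R^d$. Then $(F(x)-F(y))\cdot(x-y)\le|x-y|^2-\frac14|x-y|^4$, which implies \eqref{A1}. The Jacobian of $|x|^2x$ is symmetric and lies between $|x|^2I$ and $3|x|^2I$. Averaging it over a segment gives \eqref{sector} with $L_1=4$ and $L_2=3$. So Theorem \ref{sdethm} gives exponential convergence for every $H\ne1/2$ and every noise strength. When $d=1$, \eqref{sector} always follows from \eqref{A1}, with $L_1=2C_3$ and $L_2=1$.

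\section{Conclusions and Future Directions}

Delivering a nudging term through a memoryless part of the noise gives a coupling that can be restarted without waiting. With it we proved uniqueness of the stationary solution, and a mixing rate, for the 2D NSE driven by fBm or by a broad class of stationary Gaussian forces. We also proved exponential ergodicity for non-convex SDEs with additive fBm. We do not know whether the exponent $2\min\{H,1-H\}$ is optimal for the NSE. Other questions left open are multiplicative noise, forces that are analytic in time, and forcing by a number of modes independent of the viscosity.

\end{document}
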